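\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{tw}{Theorem}[subsection]
\newtheorem{lm}[tw]{Lemma}
\newtheorem{wn}[tw]{Corollary}
\newtheorem{pr}[tw]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\vep}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\negl}{\mathrm{negl}}

\title{Prime numbers and H\"older continuous extensions of rotations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\alpha$ be any irrational number, let $c\in\Z$, and let $f\colon\T\to\R$ be H\"older continuous with exponent greater than $1/2$. We prove a prime number theorem for $T_{c,f}(x,y)=(x+\alpha,y+cx+f(x))$: if $T_{c,f}$ is uniquely ergodic, then every orbit is equidistributed at prime times. This was known for $c=0$ and analytic $f$ of zero mean. We also describe the averages along primes without assuming unique ergodicity.
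\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Lambda$ and $\mu$ be the von Mangoldt and M\"obius functions. The prime number theorem can be stated as $\sum_{n\le N}\Lambda(n)\sim N$ or as $\sum_{n\le N}\mu(n)=o(N)$, and each form has a dynamical counterpart. For $\mu$ it is Sarnak's conjecture \cite{Sa}, which predicts that $\sum_{n\le N}g(T^nz)\mu(n)=o(N)$ for every zero entropy homeomorphism $T$, every continuous $g$ and every point $z$. For $\Lambda$, a homeomorphism $T$ preserving a measure $\lambda$ is said to \emph{satisfy a prime number theorem} if
\begin{equation}\label{eq:pnt}
\frac1N\sum_{p\le N}g(T^pz)\log p\to\int g\,d\lambda
\end{equation}
for every continuous $g$ and every $z$. Much less is known about \eqref{eq:pnt}. The usual criterion for M\"obius disjointness \cite{Ka,BSZ} relies on small prime factors, and so says nothing about primes.

We study the Anzai skew products
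\begin{equation}\label{eq:T}
T_{c,f}(x,y)=(x+\alpha,\,y+cx+f(x)),\qquad (x,y)\in\T^2,
\end{equation}
where $\T=\R/\Z$, $c\in\Z$ and $f\colon\T\to\R$; here $\lambda$ is Lebesgue measure. Liu and Sarnak \cite{LS} proved M\"obius disjointness for a class of analytic $f$. Ku\l aga-Przymus and Lema\'nczyk \cite{KL} proved it for $f\in C^{1+\delta}$ and generic $\alpha$. After the work in \cite{Wa,HWY,KLR1}, de Faveri \cite{dF} reached $f\in C^{1+\delta}$ and every $\alpha$. The H\"older case is recorded as open in \cite{CWZ}. For primes, the closest result is due to Kanigowski, Lema\'nczyk and Radziwi\l\l.

\begin{tw}[\cite{KLR2}]
Let $f$ be real-analytic with zero mean. If $T_{0,f}$ is uniquely ergodic, then it satisfies a prime number theorem.
\end{tw}

They show that this fails for some continuous $f$. They ask whether it holds for $f\in C^\infty$, what the optimal smoothness exponent is, and whether the averages in \eqref{eq:pnt} converge without unique ergodicity. Our main result shows that no differentiability is needed at all.

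\begin{tw}\label{thm:main}
Let $\alpha\notin\Q$ and $c\in\Z$, and let $f$ be H\"older continuous with exponent $\gamma>1/2$. Put $T=T_{c,f}$. There is an integer $d_T\ge1$ such that for every $g\in C(\T^2)$,
\[
\frac1N\sum_{p\le N}g(T^pz)\log p-\frac{d_T}{\varphi(d_T)N}\sum_{\substack{n\le N\\ (n,d_T)=1}}g(T^nz)\to0
\]
uniformly in $z\in\T^2$. If $T$ is uniquely ergodic, then $d_T=1$ and \eqref{eq:pnt} holds uniformly in $z$.
\end{tw}

Unique ergodicity holds whenever $c\ne0$ and $f$ is Lipschitz \cite{Fu}. By \cite{KL}, it also holds for generic $\alpha$ when $f\in C^{1+\delta}$ is not a trigonometric polynomial.

\begin{wn}\label{cor:main}
Let $T$ be as in Theorem~\ref{thm:main}.
\begin{enumerate}[(i)]
\item $T$ satisfies a prime number theorem if and only if it is uniquely ergodic.
\item If $T$ is minimal, then $\{T^pz: p\text{ prime}\}$ is dense for every $z$.\footnote{For analytic $f$ and $c=0$ this is announced in \cite{KLR2}.}
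\item If $T$ is minimal and $e^{2\pi i(cx+f(x))}$ is a measurable coboundary, as in Furstenberg's analytic examples \cite{Fu}, then the averages in \eqref{eq:pnt} diverge for some $g$ and $z$.
\end{enumerate}
\end{wn}

These statements come from an estimate that is uniform in $\alpha$. For $\psi\colon\T\to\mathbb S^1$ write $\psi^{(n)}(x)=\psi(x)\psi(x+\alpha)\cdots\psi(x+(n-1)\alpha)$, and let $[\psi]_\gamma$ be the H\"older seminorm. Let $\one_w(n)$ be $1$ if $n$ has no prime factor below $w$, and $0$ otherwise. Put
\[
\Lambda_w(n)=\one_w(n)\prod_{p<w}(1-1/p)^{-1}.
\]

\begin{tw}\label{thm:unif}
Let $\gamma>1/2$ and $C_0>0$. For all $\alpha\in\R$, $x\in\T$, all $\psi\colon\T\to\mathbb S^1$ with $[\psi]_\gamma\le C_0$, and $2\le w\le\log N$, we have
\[
\sum_{n\le N}(\Lambda-\Lambda_w)(n)\,\psi^{(n)}(x)\ll \frac N{w^{1/5}},\qquad
\sum_{n\le N}\mu(n)\,\psi^{(n)}(x)\ll\frac N{(\log N)^{1/3}}.
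\]
The implied constants depend only on $\gamma$ and $C_0$.
\end{tw}

The second bound is Sarnak's conjecture for these maps, with a rate. Besides classical tools we use one deep result, of Matom\"aki, Radziwi\l\l, Shao, Tao and Ter\"av\"ainen. We need only its linear case. As usual, $e(t)=e^{2\pi it}$.

\begin{tw}[{\cite[Theorem 1.1(i),(ii)]{MRSTT}}]\label{thm:mrstt}
Let $\vep,A>0$, $N^{1/3+\vep}\le H\le N^{1-\vep}$ and $Z=\exp((\log N)^{1/10})$. Let $u=\Lambda-\Lambda_Z$ or $u=\mu$. Then
\[
\sup_{\theta\in\R}\Big|\sum_{x<n\le x+H}u(n)e(n\theta)\Big|\le \frac{H}{\log^AN}
\]
for all $x\in[N,2N]$ outside a set of measure $O_{A,\vep}(N\log^{-A}N)$.
\end{tw}

We split the sequence $\psi^{(n)}(x)$ according to its spectral measure. One part is locally a short sum of exponentials, and Theorem~\ref{thm:mrstt} applies to it. For the other part we estimate type I sums up to about $N^{1/2}$ and type II sums up to $N^{1/3}$. These are the ranges required by the sieve of Duke, Friedlander and Iwaniec \cite{DFI}.

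Several ideas come from earlier work. Using van der Corput's inequality in a type II sum to make it depend on few digits is the method of Mauduit and Rivat \cite{MR}. Drmota, M\"ullner and Spiegelhofer \cite{DMS} adapted it to a cocycle over the golden rotation. Periodic approximation of the skew product is used in \cite{KLR2}. The count of additive quadruples in Lemma~\ref{lm:op} is in the spirit of Gowers \cite{Go}.

The main new step concerns $\alpha$ close to a rational $l/q$. There we replace the rotation by a rational one and difference a second time, in a direction that exists only modulo $q$. This turns the type II sum into a bound for an average of time-frequency shifts along a modular hyperbola.

We do not settle the range $0<\gamma\le1/2$. The Appendix contains the classical estimates that we use and a remark on that range.

\section{Results}

\subsection{On the strategy of the proofs}

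Until Section~\ref{se:proofs} we fix $\alpha$ and $\psi$ as in Theorem~\ref{thm:unif}. We may assume that $\gamma<1$ and, after translating $\psi$, that $x=0$. Put $a(n)=\psi^{(n)}(0)$ for $n\in\Z$, so that
\[
a(n+r)=a(n)\,\psi^{(r)}(n\alpha).
\]
Let $N$ be large and $\cL=\log N$. We write $n\sim N$ for $N<n\le2N$, and $\E$ for an average. A quantity is \emph{negligible}, written $\negl$, if it is $O_A(\cL^{-A})$ for every $A$. Our parameters are
\begin{gather*}
\vep=\frac{2\gamma-1}{100},\qquad R=\lfloor N^{1/3+2\vep}\rfloor,\qquad J=N^{2/3-5\vep},\\
Z=\exp(\cL^{1/10}),\quad D=\exp(\cL^{1/5}),\quad E_1=\cL^{100},\quad E_2=E_1^{100},\quad G=\lfloor E_2^{100}\rfloor .
\end{gather*}
Note that $RJ^{-\gamma}\le N^{-\vep}$. Most of the work goes into the following statement.

\begin{pr}\label{pr:main}
Both $\sum_{n\sim N}(\Lambda-\Lambda_Z)(n)a(n)$ and $\sum_{n\sim N}\mu(n)a(n)$ are $O(N\cL^{-1/3})$.
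\end{pr}

By Dirichlet's theorem,
\[
\alpha=\frac{l+\vartheta}{q},\qquad (l,q)=1,\quad 1\le q\le N^{1-\vep},\quad|\vartheta|\le N^{\vep-1}.
\]
In particular,
\begin{equation}\label{eq:sep}
\|j\alpha\|\ge 1/(2q)\qquad\text{for }0<|j|\le q/2 .
\end{equation}
There are three cases:
\[
\text{(I) } q\le G^{100/\vep},\qquad \text{(II) } G^{100/\vep}<q\le N^{2/3-4\vep},\qquad\text{(III) } q>N^{2/3-4\vep}.
\]
In each of them we will write $a=s+b$, where:
\begin{enumerate}[(a)]
\item on most intervals of length $N^{1/3+\vep}$, the sequence $s$ is close to a short sum of exponentials;
\item $b$ has small type I sums of level $\sqrt N/D$;
\item $b$ has small type II sums with a prime variable between $Z$ and $2N^{1/3}$.
\end{enumerate}

\subsection{General remarks}

For a trigonometric polynomial $F(\theta)=\sum_uc_ue(u\theta)$ and a sequence $v$, put
\[
\|F\|_A=\sum_u|c_u|,\qquad Fv(n)=\sum_uc_uv(n+u).
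\]

A \emph{model} on an interval $I\subset\Z$ consists of a number $\beta$, points $t_n=t_0+n\beta\in\T$, and a probability measure $m$ invariant under the rotation by $\beta$. The operator $V\rho(t)=\psi(t)\rho(t+\beta)$ is unitary on $L^2(m)$. The \emph{spectral measure} of the model is the probability measure on $\T$ whose $r$th Fourier coefficient is $\int V^r1\,dm$. We use two kinds of models.
\begin{itemize}
\item The \emph{global model} has $I=\Z$, $\beta=\alpha$, $t_n=n\alpha$ and Lebesgue measure. Its spectral measure is denoted by $\sigma$.
\item In cases (I) and (II), we partition $\Z$ into \emph{blocks} $I=(n_I,n_I+B]$ of length $B=q\lfloor N^{1/3+3\vep}\rfloor\le N^{1-\vep}$. The model of $I$ has $\beta=l/q$ and $t_n=x_I+nl/q$, where $x_I=n_I\vartheta/q$. Its measure is the uniform measure on these $q$ points, and its spectral measure is denoted by $\sigma_I$.
\end{itemize}
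In case (III) we agree that there is a single block $I=\Z$, carrying the global model, so that $\sigma_I=\sigma$.

\begin{lm}\label{lm:model}
Consider one of these models, with interval $I$ and spectral measure $\sigma_*$. For $n\in I$ and $|r|\le4R$,
\begin{equation}\label{eq:shadow}
a(n+r)=a(n)\,V^r1(t_n)+O(N^{-\vep}).
\end{equation}
Let $\deg F\le2R$ and $\|F\|_A\le\cL^{O(1)}$. Put $\rho=F(V)1$ and $\Psi_r=V^r\rho\cdot\ov\rho$. Then:
\begin{enumerate}[(i)]
\item $Fa(n+r)\ov{Fa(n)}=\Psi_r(t_n)+\negl$ for $n\in I$ and $|r|\le2R$;
\item $\|\Psi_r\|_\infty\le\|F\|_A^2$ and $[\Psi_r]_\gamma\ll\|F\|_A^2(|r|+\deg F)$;
\item $\int\Psi_r\,dm$ is the $r$th Fourier coefficient of $|F|^2\sigma_*$;
\item $\Psi_r(t+u\beta)\ov{\Psi_r(t)}=\Psi_u(t+r\beta)\ov{\Psi_u(t)}$ for all $r,u\in\Z$.
\end{enumerate}
In the global model, \eqref{eq:shadow} and (i) hold without error terms.
\end{lm}

\begin{proof}
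In the model of a block, $\|n\alpha-t_n\|\le2B|\vartheta|/q\le1/J$ for $|n-n_I|\le2B$. Comparing the $|r|$ factors of the two cocycles gives \eqref{eq:shadow}, with error $O(RJ^{-\gamma})$, and (i) follows. For (ii), use $|V^u1|=1$ and $[V^u1]_\gamma\le C_0|u|$. Part (iii) is the spectral theorem. Finally,
\begin{equation}\label{eq:shiftPsi}
\Psi_r(t+u\beta)=V^{r+u}\rho(t)\,\ov{V^u\rho(t)},
\end{equation}
so both sides of (iv) equal $V^{r+u}\rho\cdot\ov{V^u\rho}\cdot\ov{V^r\rho}\cdot\rho$.
\end{proof}

For $H\in\N$ let $W_H(u)=H^{-1}\max(0,1-|u|/H)$, and put
\[
\kappa_H(\theta)=\sum_uW_H(u)e(u\theta)=\Big(\frac{\sin\pi H\theta}{H\sin\pi\theta}\Big)^2,\qquad \kappa_{H,i}(\theta)=\kappa_H(\theta-i/H).
\]
Then $\sum_{i=1}^H\kappa_{H,i}=1$, $\|\kappa_{H,i}\|_A=1$ and
\begin{equation}\label{eq:narrow}
\big\|(e(\theta)-e(i/H))\,\kappa_{H,i}(\theta)\big\|_A\le2/H .
\end{equation}

\begin{lm}\label{lm:filter}
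Let $\sigma_*$ be a probability measure on $\T$, let $H\in\N$ and $E\ge1$. Put
\[
\cI=\Big\{1\le i\le H:\int\kappa_{H,i}\,d\sigma_*>1/E\Big\},\qquad P=\sum_{i\in\cI}\kappa_{H,i}.
\]
Then $|\cI|\le E$ and $0\le P\le1$. Every positive measure $\sigma'\le(1-P)^2\sigma_*$ satisfies
\[
\sum_{|r|\le X}|\widehat{\sigma'}(r)|^2\ll XE^{-1/2}\qquad\text{for }X\ge H .
\]
\end{lm}

\begin{proof}
The first two claims follow from $\sum_i\kappa_{H,i}=1$. Let $Y$ be an arc of length $1/H$. Then $\sigma'(Y)\le\sum_{i\notin\cI}\int_Y\kappa_{H,i}\,d\sigma_*$. The $O(E^{1/2})$ indices with $i/H$ within $E^{1/2}/H$ of $Y$ contribute at most $1/E$ each. The others contribute $O(E^{-1/2})$ in total, because $\kappa_H(\theta)\ll(H\|\theta\|)^{-2}$. Hence $\sigma'(Y)\ll E^{-1/2}$. With $X'=\lceil2X\rceil$ we have $\kappa_{X'}(\theta)\ll\min(1,(H\|\theta\|)^{-2})$, so
\[
\frac1X\sum_{|r|\le X}|\widehat{\sigma'}(r)|^2\ll\iint\kappa_{X'}(\theta-\theta')\,d\sigma'(\theta)\,d\sigma'(\theta')\ll E^{-1/2}.\qedhere
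\]
\end{proof}

We can now define the decomposition. In case (I) we take $s=a$ and $b=0$. In cases (II) and (III), let $\cI$ and $P$ be given by Lemma~\ref{lm:filter} for $(\sigma,G,E_1)$. For each block $I$, let $Q_I$ be the polynomial given by the same lemma for $(\sigma_I,R,E_2)$. On the block $I$ put
\[
s=Q_IPa,\qquad b_0=(1-P)a,\qquad b_i=(1-Q_I)\kappa_{G,i}\,a\quad(i\in\cI).
\]
Then $b=a-s=b_0+\sum_{i\in\cI}b_i$, with $|b_0|\le2E_1$ and $|b_i|\le2E_2$. The definition of $b_0$ does not depend on the block. We write $\sigma_0=(1-P)^2\sigma$. By Lemma~\ref{lm:filter} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:sigma0}
\sum_{|u|<G}|\widehat{\sigma_0}(u)|\ll GE_1^{-1/4}.
\end{equation}

The sequence $b$ is not uniformly bounded. The second part of the next lemma compensates for this.

\begin{lm}\label{lm:mean}
\begin{enumerate}[(i)]
\item In case (III), let $\Psi_r$ be as in Lemma~\ref{lm:model}, with $|r|\le2R$, and let $d\le N^{\vep/3}$. Then
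\[
\sum_{n\sim N,\ d\mid n}\Psi_r(n\alpha)=\frac Nd\int_\T\Psi_r+O(N^{1-\vep}\cL^{O(1)}).
\]
\item In all cases, with $y=N^{\vep/60}$,
\[
\sum_{n\sim N}|b(n)|^2\ll N,\qquad\sum_{n\sim N}\one_y(n)|b(n)|^2\ll \frac{N\log\cL}{\cL}.
\]
\end{enumerate}
\end{lm}

\begin{proof}
(i) Replace $\Psi_r$ by its Fej\'er mean of degree $J$, at a cost of $N^{-\vep}\cL^{O(1)}$ per term. Since $Jd\le q/4$, the points $jd\alpha$, $|j|\le J$, are $1/(2q)$-separated by \eqref{eq:sep}. The nonzero frequencies therefore contribute
\[
\ll\|\Psi_r\|_\infty\Big(\sum_{0<|j|\le J}\|jd\alpha\|^{-2}\Big)^{1/2}\ll q\cL^{O(1)}.
\]

(ii) On a block $I$, apply Lemma~\ref{lm:model} with $F=1-Q_IP$. Since $|F|\le1$, we get $|b(n)|^2=\Psi_0(t_n)+\negl$, where $\Psi_0\ge0$ and $\int\Psi_0\,dm\le1$.

In case (III), the first bound is (i) with $d=1$. For the second, majorize $\one_y$ by the sieve weight of level $y^{20}$ from Lemma~\ref{lm:sieve} and apply (i) to each term.

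In case (II), the function $n\mapsto\Psi_0(t_n)$ is $q$-periodic on $I$, which gives the first bound. By the upper bound sieve, each residue class modulo $q$ contains $O(B/(\varphi(q)\cL))$ integers $n\in I$ with $\one_y(n)=1$. Since $q/\varphi(q)\ll\log\cL$, the second bound follows.
\end{proof}

\subsection{The structured part}

\begin{pr}\label{pr:str}
For $u=\Lambda-\Lambda_Z$ and for $u=\mu$, the average $\E_{n\sim N}u(n)s(n)$ is negligible.
\end{pr}

\begin{proof}
Let $H=N^{1/3+\vep}$. We claim that for all $x\in[N,2N]$, outside a negligible proportion, $s$ agrees on $(x,x+H]$ up to a negligible error with a sum $\sum_jc_je(n\theta_j)$ having $\sum_j|c_j|\le\cL^{O(1)}$.

In case (I) use \eqref{eq:shadow} with $n=\lfloor x\rfloor$. Since $\beta=l/q$, we have $V^{r+q}1(t)=V^r1(t)\,V^q1(t)$. So $r\mapsto V^r1(t)$ is an exponential times a $q$-periodic sequence of modulus one, and $q\le\cL^{O(1)}$.

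In the other cases we may assume that $(x,x+H]$ lies in one block. There $s$ is a sum of at most $E_2$ sequences $v=\kappa_{R,j}Pa$. Each satisfies $|v|\le E_1$ and, by \eqref{eq:narrow}, $|v(n+1)-e(j/R)v(n)|\le2E_1/R$. On $(x,x+H]$, such a $v$ is a multiple of $e(jn/R)$ up to $O(E_1N^{-\vep})$. This proves the claim.

Finally,
\[
\sum_{n\sim N}u(n)s(n)=\frac1H\int_N^{2N}\sum_{x<n\le x+H}u(n)s(n)\,dx+O(H\cL^{O(1)}),
\]
and we apply Theorem~\ref{thm:mrstt} with $A$ arbitrarily large.
\end{proof}

Case (I) of Proposition~\ref{pr:main} is now proved. In the next three subsections we assume (II) or (III).

\subsection{Type I sums}

\begin{pr}\label{pr:I}
Let $\nu(n)=\sum_{k\mid n}\lambda_k$, where $|\lambda_k|\le1$ and $\lambda_k=0$ for $k>\sqrt N/D$. Then $\E_{n\sim N}\nu(n)b(n)\ll\cL^{-10}$.
\end{pr}

\begin{proof}
\emph{The sequence $b_0$.} Use the global model with $F=1-P$. By van der Corput's inequality \eqref{eq:vdc},
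\[
|\E_{n\sim N}\nu(n)b_0(n)|^2\le\sum_uW_G(u)\big|\E_{n\sim N}\nu(n+u)\ov{\nu(n)}\Psi_u(n\alpha)\big|+\negl .
\]
We have $\E|\nu|^2\ll\cL^3$. Replace $\Psi_u$ by its Fej\'er mean of degree $G^4$, at a cost of $O(\cL^3E_1^2/G)$. By \eqref{eq:sigma0}, the zero frequency contributes $O(\cL^3E_1^{-1/4})$.

For $0<|j|\le G^4$, expand both factors $\nu$ and group the pairs $(k,k')$ by $d=[k,k']$. This gives
\begin{align*}
\sum_{n\sim N}\nu(n+u)\ov{\nu(n)}e(jn\alpha)&\ll\sum_{d\le N/D^2}\tau_3(d)\min\Big(\frac Nd,\frac1{\|dj\alpha\|}\Big)\\
&\ll N\cL^5\Big(\frac{|j|}q+\frac{|j|}{D^2}+\frac qN\Big)^{1/2}.
\end{align*}
The last step uses the Cauchy--Schwarz inequality, the bound $\sum_{d\le N}\tau_3(d)^2/d\ll\cL^9$, and \eqref{eq:vin} in the variable $d|j|$. The coefficients of the Fej\'er mean have total size $O(E_1^2G^2)$, and $q>G^{100/\vep}$. So the nonzero frequencies contribute $O(1/G)$. Hence $\E\nu b_0\ll\cL^{3/2}E_1^{-1/8}=\cL^{-11}$.

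\emph{The sequences $b_i$, $i\in\cI$.} Let $v$ be the restriction of $b_i$ to $(N,2N]$, and let $\widehat v(\theta)=N^{-1}\sum_nv(n)e(n\theta)$. For $|r|<R$, the average $\E_{n\sim N}b_i(n+r)\ov{b_i(n)}$ is, up to a negligible error, an average over blocks of $\widehat{\sigma_I'}(r)$, where
\[
\sigma_I'=(1-Q_I)^2\kappa_{G,i}^2\,\sigma_I .
\]
This follows from Lemma~\ref{lm:model}, together with periodicity in case (II) and Lemma~\ref{lm:mean}(i) in case (III). By \eqref{eq:vdc} with $H=R$ and Lemma~\ref{lm:filter},
\begin{equation}\label{eq:supv}
\sup_\theta|\widehat v(\theta)|\ll E_2^{-1/8}.
\end{equation}

By \eqref{eq:narrow}, $v(n+1)-e(i/G)v(n)\ll E_2/G$, except at the ends of the blocks and of $(N,2N]$. Call $\theta$ \emph{near} if $\|\theta+i/G\|\le G^{-1/2}$, and \emph{far} otherwise. Apply the large sieve to $v$ and to this difference. Summing over the reduced fractions $\theta$ with denominator at most $\sqrt N$, we get
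\[
\sum_\theta|\widehat v(\theta)|^2\ll E_2^2,\qquad\sum_{\theta\text{ far}}|\widehat v(\theta)|^2\ll E_2^2/G .
\]

Now $\nu(n)=\sum_\theta w_\theta e(n\theta)$, where $w_\theta=\sum_{d\mid k}\lambda_k/k\ll\cL/d$ if $\theta$ has denominator $d$. Consider the range $X\le d<2X$. By Cauchy--Schwarz, the far fractions contribute $O(\cL E_2G^{-1/2})$ to $\E\nu b_i$. There are $O(1+X^2G^{-1/2})$ near fractions. If $X\le G^{1/4}$, they contribute $O(\cL E_2^{-1/8})$ by \eqref{eq:supv}. Otherwise they contribute $O(\cL E_2G^{-1/4})$ by Cauchy--Schwarz. Thus $\E\nu b_i\ll\cL^2E_2^{-1/8}$. It remains to sum over the at most $E_1$ indices $i$.
\end{proof}

\subsection{Type II sums}

Let $Z/2\le K\le2N^{1/3}$ and $M=\lfloor2N/K\rfloor$. Let $\cP_K$ be the set of primes in $(K,2K]$ that do not divide $q$, so that $|\cP_K|\gg K/\cL$. In this subsection $\E_k$ is the average over $\cP_K$. For a sequence $v$ put
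\[
\cT(v)=\E_{k_1}\E_{k_2}\big|\E_{m\le M}\,v(k_1m)\ov{v(k_2m)}\big|^2 .
\]

\begin{pr}\label{pr:II}
We have $\cT(b_0)\ll\cL^2E_1^{-1/4}$, and $\cT(b_i)\ll\cL^2E_2^{-1/2}$ for $i\in\cI$.
\end{pr}

Let $v$ be one of these sequences. Suppose that $R'\le R$ and that $K/R'$ is negligible, and put $H=\lfloor R'/K\rfloor$. Applying \eqref{eq:vdc} in the variable $m$ and then averaging over $k_1$ and $k_2$, we obtain
\begin{equation}\label{eq:II}
\cT(v)\le\sum_{h\ne0}W_H(h)\,\E_{m\le M}\big|\E_k\,v(km+kh)\ov{v(km)}\big|^2+\negl .
\end{equation}
A nonzero integer of size $N^{O(1)}$ has $O(\cL)$ prime factors. Hence for every function $X\ge0$,
\begin{equation}\label{eq:kh}
\sum_{h\neq0}W_H(h)\,\E_kX(kh)\ll\frac{\cL^2}{R'}\sum_{|r|\le2R'}X(r).
\end{equation}
The proof of Proposition~\ref{pr:II} occupies the rest of this subsection.

\subsubsection{Case (III), and case (II) with $v=b_0$ and $K\le q^{1/2+\vep}$}

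In both situations $v=Fa$ for a single polynomial $F$, and we use the global model. In the first take $(R',J')=(R,J)$. In the second take $(R',J')=(q^{1/2+2\vep},q^{1-\vep})$; here $q\ge Z/2$, so $q^{-\vep}$ is negligible. In both situations $\deg F\le2R'$, and the quantities
\[
K/R',\qquad R'J'^{-\gamma},\qquad J'/q,\qquad J'K/N
\]
are negligible.

Let $\sigma'=|F|^2\sigma$, and let $C_r(j)$ be the coefficients of the Fej\'er mean of $\Psi_r$ of degree $J'$. The inner average in \eqref{eq:II} equals
\[
\E_k\widehat{\sigma'}(kh)+\sum_{0<|\xi|\le2J'K}c_\xi\,e(\xi m\alpha)+\negl,\qquad c_\xi=\frac1{|\cP_K|}\sum_{k\in\cP_K,\ k\mid\xi}C_{kh}(\xi/k).
\]
By \eqref{eq:kh} and Lemma~\ref{lm:filter}, the first term contributes $O(\cL^2E_1^{-1/2})$ if $v=b_0$, and $O(\cL^2E_2^{-1/2})$ if $v=b_i$.

Each $\xi$ has $O(\cL)$ prime factors, so Cauchy--Schwarz and Parseval give $\sum_\xi|c_\xi|^2\ll\cL^{O(1)}/K$. Split the range of $\xi$ into $O(J'K/q+1)$ intervals of length at most $q/2$. On each of them apply the large sieve, using \eqref{eq:sep}. We get
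\[
\E_{m\le M}\Big|\sum_\xi c_\xi e(\xi m\alpha)\Big|^2\ll\cL^{O(1)}\Big(\frac{J'}q+\frac1K\Big)\Big(1+\frac qM\Big).
\]
This is negligible, since $M\asymp N/K$ and $q\le N^{1-\vep}$.

\subsubsection{Case (II): reduction to $\Z/q\Z$}

In the remaining situations we take $R'=R$ and use the models of the blocks. Functions on $\Z/q\Z$ carry the normalized $L^2$ norm, and $\bar k$ is the inverse of $k$ modulo $q$. Let $\Psi_{I,r}$ be the function of Lemma~\ref{lm:model} attached to $v$ on the block $I$, and expand
\[
\Psi_{I,r}(x_I+nl/q)=\sum_{j\bmod q}A_{I,r}(j)\,e(jn/q).
\]

Cut $[1,M]$ into intervals $\cM$ of $q$ integers, discarding a negligible remainder. Given $\cM$ and $k$, let $I_k$ be the block containing $k\min\cM$. For fixed $k$ and $h$, both $k\cM$ and $k(\cM+h)$ lie in $I_k$ for all but a proportion $O((Kq+R)/B)=O(N^{-\vep})$ of the intervals $\cM$. So \eqref{eq:II} becomes
\[
\cT(v)\le\sum_{h\ne0}W_H(h)\,\E_\cM\|\Phi\|^2+\negl,
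\]
where $\Phi=\E_k\Phi_k$ and $\Phi_k$ is the function on $\Z/q\Z$ given by
\[
\Phi_k(m)=\Psi_{I_k,kh}(x_{I_k}+kml/q)=\sum_jA_{I_k,kh}(j)\,e(jkm/q).
\]

Let $\Xi\subset\Z/q\Z$ be invariant under multiplication by units, and let $\Pi$ be the projection onto the frequencies in $\Xi$. Then
\[
\|\Pi\Phi\|^2\le\E_k\sum_{j\in\Xi}|A_{I_k,kh}(j)|^2 .
\]
Only the $O(N/B)$ blocks meeting $[1,4N]$ occur as $I_k$. For fixed $k$, each of them occurs for a proportion $O(B/N)$ of the intervals $\cM$. Averaging over $\cM$ first and then using \eqref{eq:kh}, we obtain
\begin{equation}\label{eq:low}
\sum_{h\ne0}W_H(h)\,\E_\cM\|\Pi\Phi\|^2\ll\cL^2\max_I\frac1R\sum_{|r|\le2R}\ \sum_{j\in\Xi}|A_{I,r}(j)|^2 .
\end{equation}
It remains to bound the right-hand side of \eqref{eq:low}, and to bound $\|\Phi-\Pi\Phi\|^2$ for fixed $h$ and $\cM$.

\subsubsection{Case (II), $v=b_i$}

Take $\Xi=\{0\}$. By Lemmas~\ref{lm:model}(iii) and~\ref{lm:filter}, the right-hand side of \eqref{eq:low} is $O(\cL^2E_2^{-1/2})$.

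By \eqref{eq:narrow}, $\|V\rho-e(i/G)\rho\|_\infty\ll E_2/G$. Then \eqref{eq:shiftPsi} gives $\Psi_{I,r}(t+l/q)-\Psi_{I,r}(t)\ll E_2^2/G$. With $\delta=G^{-1/2}$, Parseval's identity yields
\[
\sum_{\|j/q\|>\delta}|A_{I,r}(j)|^2\ll E_2^4/G .
\]
So, at a cost of $O(E_2^4/G)$, we may delete these frequencies from every $\Phi_k$.

The $\xi$th Fourier coefficient of $\Phi$ is now an average of $A_{I_k,kh}(\xi\bar k)$ in which only the $k$ with $\|\xi\bar k/q\|\le\delta$ contribute. Let $\xi\not\equiv0$. Such a $k$ divides a nonzero integer congruent to $\xi$ modulo $q$ and of size at most $2\delta qK$. There are at most $4\delta K+1\ll\delta K$ such integers. So these $k$ form a proportion $O(\delta\cL^2)$ of $\cP_K$. By Cauchy--Schwarz,
\[
\|\Phi-\Pi\Phi\|^2\ll\delta\cL^2\,\E_k\sum_j|A_{I_k,kh}(j)|^2+E_2^4/G\ll\cL^2E_2^4G^{-1/2}.
\]
This is $O(\cL^2E_2^{-1/2})$, as required.

\subsubsection{Case (II), $v=b_0$ and $K>q^{1/2+\vep}$}

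Here $F=1-P$ and $\beta=l/q$ are the same for all blocks. So $\rho$ and $\Psi_r=\Psi_{I,r}$ do not depend on $I$. Recall that $G\le q^{\vep/100}$. Let $\Xi$ be the set of elements of $\Z/q\Z$ of additive order at most $q^{1/10}$, so that $|\Xi|\le q^{1/5}$.

\begin{lm}
For every block $I$ and every $r\in\Z$,
\[
\sum_{0\le u<G}\ \sum_{j\in\Xi}|A_{I,r+u}(j)|^2\ll GE_1^{-1/4}.
\]
In particular, the right-hand side of \eqref{eq:low} is $O(\cL^2E_1^{-1/4})$.
\end{lm}

\begin{proof}
Work in the space $L^2(m)$ of the block $I$. Put $\chi_j(t_n)=e(jn/q)$ and $y_{u,j}=V^{-u}(\rho\chi_j)$. Then
\[
A_{I,r+u}(j)=\langle V^r\rho,y_{u,j}\rangle,\qquad|\langle y_{u,j},y_{u',j'}\rangle|=|A_{I,u'-u}(j'-j)| .
\]
We estimate the row sums of this Gram matrix. For $|u|<G$ we have $[\Psi_u]_\gamma\ll E_1^2G$.

If $j\ne j'$ lie in $\Xi$, then $j'-j$ has order between $2$ and $q^{1/5}$. So translation by some $d/q$ with $0<d\le q^{1/5}$ multiplies $\chi_{j'-j}$ by a constant at distance at least $1$ from $1$. It follows that
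\[
|A_{I,u}(j'-j)|\le\sup_t|\Psi_u(t+d/q)-\Psi_u(t)|\ll E_1^2Gq^{-2/5}.
\]
These entries contribute $O(1)$ to each row sum.

Next, $A_{I,u}(0)=\int_\T\Psi_u+O(E_1^2Gq^{-1/2})$. Changing $\beta$ from $l/q$ to $\alpha$ changes $\Psi_u$ negligibly, so
\[
A_{I,u}(0)=\widehat{\sigma_0}(u)+O(1/G).
\]
By \eqref{eq:sigma0}, every row sum is $O(GE_1^{-1/4})$. Since $\|V^r\rho\|_{L^2(m)}\le1$, the lemma follows from \eqref{eq:bessel}.
\end{proof}

Below, $\sum_k^*$ runs over all integers $k\in(K,2K]$ coprime to $q$.

\begin{lm}\label{lm:op}
Let $K\ge q^{1/2+\vep}$, let $j,u\in\Z$ satisfy $(ju,q)\le q^{1/10}$, and let $|c_k|\le1$. Then the operator
\[
Uy(m)=\frac1K\sum\nolimits^*_k c_k\,e(jkm/q)\,y(m+u\bar k)
\]
on $L^2(\Z/q\Z)$ has norm $O(q^{-\vep/2})$.
\end{lm}

\begin{proof}
We have $\|U\|^4\le\operatorname{tr}(U^*UU^*U)$. A product of translations and modulations has trace zero unless its total translation and total modulation both vanish. In that case the trace has modulus $q$. Put $q'=q/(ju,q)\ge q^{9/10}$. Then $\|U\|^4\le qK^{-4}\mathcal N$, where $\mathcal N$ counts the quadruples with
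\[
k_1+k_3\equiv k_2+k_4,\qquad\bar k_1+\bar k_3\equiv\bar k_2+\bar k_4\pmod{q'}.
\]
These congruences give $(k_1+k_3)(k_1k_3-k_2k_4)\equiv0$. Eliminating $k_4$, we get
\[
q'\mid(k_1+k_3)(k_1-k_2)(k_3-k_2).
\]
The three factors determine $k_1,k_2,k_3$. The product vanishes for $O(K^2)$ triples. Otherwise $q'=d_1d_2d_3$, with each $d_i$ dividing the corresponding nonzero factor, and this leaves $O(\tau_3(q)K^3/q')$ triples. Given the triple, there are $O(K/q'+1)$ choices of $k_4$. Hence
\[
\|U\|^4\ll q\Big(\frac1{K^2}+\frac{\tau_3(q)}{Kq'}\Big)\Big(\frac K{q'}+1\Big)\ll q^{-2\vep}.\qedhere
\]
\end{proof}

Fix $h$ and $\cM$, and put $y=\Phi-\Pi\Phi$. We will show that
\begin{equation}\label{eq:high}
\|y\|^2\ll\cL E_1^4/G,
\end{equation}
which completes the proof of Proposition~\ref{pr:II}.

We have $\|y\|^2=\E_k\langle\Phi_k,y\rangle$. The definition of $\Phi_k$ makes sense for every $k$ coprime to $q$. By Cauchy--Schwarz and positivity,
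\[
\|y\|^4\ll\frac\cL K\sum\nolimits^*_k|\langle\Phi_k,y\rangle|^2 .
\]
In $\langle\Phi_k,y\rangle$, average over the translations $m\mapsto m+u\bar k$ with $0\le u<G$, and apply Cauchy--Schwarz again. This gives
\[
|\langle\Phi_k,y\rangle|^2\le\sum_uW_G(u)\,\E_{m\bmod q}\,\Phi_k(m+u\bar k)\ov{\Phi_k(m)}\;\ov{y(m+u\bar k)}\,y(m).
\]
Put $t=x_{I_k}+kml/q$. By Lemma~\ref{lm:model}(iv),
\[
\Phi_k(m+u\bar k)\ov{\Phi_k(m)}=\Psi_{kh}(t+ul/q)\ov{\Psi_{kh}(t)}=\Psi_u(t+khl/q)\ov{\Psi_u(t)} .
\]
The last expression involves only $\Psi_u$ with $|u|<G$, and this function has a small H\"older seminorm.

The term $u=0$ contributes $O(E_1^4\|y\|^2/G)$. For $u\ne0$, replace $\Psi_u$ by its Fej\'er mean $\sum_{|j|\le G^4}C(j)e(jt)$, at the same cost. It remains to bound
\begin{multline*}
\sum_{j_1,j_2}C(j_1)\ov{C(j_2)}\ \frac1K\sum\nolimits^*_k e\Big(\frac{j_1khl}q+(j_1-j_2)x_{I_k}\Big)\\
\times\E_m\,e\Big(\frac{(j_1-j_2)lkm}q\Big)\ov{y(m+u\bar k)}\,y(m).
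\end{multline*}

If $j_1\ne j_2$, then $((j_1-j_2)lu,q)\le2G^5\le q^{1/10}$, and Lemma~\ref{lm:op} applies. Since $\sum_j|C(j)|\ll E_1^2G^2$, these terms contribute $O(E_1^4G^4q^{-\vep/2}\|y\|^2)$.

If $j_1=j_2$, the dependence on the block disappears, and the average over $k$ equals
\[
\sum_{\xi\notin\Xi}|\widehat y(\xi)|^2\ \frac1K\sum\nolimits^*_k e\Big(\frac{j_1hlk-\xi u\bar k}q\Big).
\]
For $\xi\notin\Xi$ we have $(\xi u,q)\le Gq^{9/10}$. By \eqref{eq:kl}, the inner average is $O(q^{-\vep/2})$. Since $\sum_j|C(j)|^2\ll E_1^4$, these terms contribute $O(E_1^4q^{-\vep/2}\|y\|^2)$.

Altogether $\|y\|^4\ll\cL E_1^4G^{-1}\|y\|^2$, which is \eqref{eq:high}. \qed

\subsection{The sieve}

Put $Y=2N^{1/3}$. We first record the form of Proposition~\ref{pr:II} that the sieve requires.

\begin{wn}\label{cor:II}
For each $m$, let $|\lambda_m|\le1$ and let $\mathcal J_m\subset[Z,Y)$ be an interval. Then
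\[
\sum_m\lambda_m\sum_{\substack{k\in\mathcal J_m\text{ prime}\\ km\sim N}}b(km)\ll N\cL^{-3}.
\]
\end{wn}

\begin{proof}
The primes $k\mid q$ contribute $O(N\cL^{O(1)}/Z)$. Split the other primes into $O(\cL)$ dyadic ranges $\cP_K$. For fixed $m$, the variable $k$ runs over an interval. The indicator of that interval is $\int_0^1\phi_m(\theta)e(k\theta)\,d\theta$, where $|\phi_m(\theta)|\ll\min(K,\|\theta\|^{-1})$. By two applications of Cauchy--Schwarz,
\[
\sum_{m\le M}\Big|\sum_{k\in\cP_K}e(k\theta)v(km)\Big|\ll N\cT(v)^{1/4}.
\]
The whole sum is therefore $O\big(N\cL^{5/2}(E_1^{-1/16}+E_1E_2^{-1/8})\big)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:main}]
By Proposition~\ref{pr:str}, it suffices to prove the estimates with $b$ in place of $a$.

Let $\nu^+\ge\one_Z$ be the weight of level $D$ from Lemma~\ref{lm:sieve}. The average of $\nu^+-\one_Z$ over $n\sim N$ is negligible. Proposition~\ref{pr:I} then gives $\sum_{n\sim N}\Lambda_Z(n)b(n)\ll N\cL^{-9}$.

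To treat $\Lambda$ we follow \cite{DFI}. Let $\omega(n)$ be the number of primes in $[Y,\sqrt N/D^2]$ that divide $n$. For $n\le2N$ we have $\omega(n)\le2$. Let $\mathcal B$ be the set of products of two primes, both larger than $\sqrt N/D^2$. An integer $n\sim N$ with $\one_Y(n)=1$ has at most two prime factors. Writing $P^-(n)$ for the least prime factor of $n$, we get, for $n\sim N$,
\begin{align*}
\one_{n\text{ prime}}+\one_{n\in\mathcal B}&=(1-\omega(n))\one_Y(n)\\
&=(1-\omega(n))\one_Z(n)-\sum_{Z\le k<Y}(1-\omega(n))\one_{P^-(n)=k}.
\end{align*}
We multiply by $b(n)$ and sum over $n\sim N$.

In the first term on the right we may replace $\one_Z$ by $\nu^+$. The function $(1-\omega)\nu^+$ satisfies the hypotheses of Proposition~\ref{pr:I}, so this term contributes $O(N\cL^{-10})$.

In the second term write $n=km$. Then $\omega(n)=\omega(m)$, and the condition $P^-(n)=k$ reads $k\le P^-(m)$. By Corollary~\ref{cor:II}, this term contributes $O(N\cL^{-3})$.

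By Chebyshev's bounds, $\mathcal B$ has $O(N\cL^{-2}\log D)$ elements in $(N,2N]$. By Cauchy--Schwarz and Lemma~\ref{lm:mean}(ii),
\[
\sum_{n\sim N,\ n\in\mathcal B}|b(n)|\ll N\cL^{-7/5}(\log\cL)^{1/2},\qquad\sum_{p\sim N}|b(p)|\ll N\cL^{-1}(\log\cL)^{1/2}.
\]
We have $\log p=\cL+O(1)$ for $p\sim N$, and higher prime powers contribute $O(N^{2/3})$. Hence $\sum_{n\sim N}\Lambda(n)b(n)\ll N\cL^{-1/3}$.

It remains to treat $\mu$. By the upper bound sieve, $O(N\cL^{-9/10})$ integers $n\sim N$ have no prime factor in $[Z,Y)$. By Lemma~\ref{lm:mean}(ii), they contribute $O(N\cL^{-9/20})$. For any other $n$, let $k$ be its least prime factor in $[Z,Y)$ and write $n=km$. Then $\mu(n)=-\mu(m)$, except for the $O(N/Z)$ integers with $k^2\mid n$. For fixed $m$ the admissible primes $k$ fill an interval, so Corollary~\ref{cor:II} applies.
\end{proof}

\subsection{Proofs of the main results}\label{se:proofs}

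We first pass from $\Lambda_Z$ to $\Lambda_w$.

\begin{lm}\label{lm:w}
If $2\le y\le y'\le\min(y^2,Z)$, then
\[
\E_{n\sim N}(\Lambda_{y'}-\Lambda_y)(n)a(n)\ll y^{-1/5}+\cL^{-1}.
\]
\end{lm}

\begin{proof}
We may assume that $y\ge5$. Put $u=\Lambda_{y'}-\Lambda_y$, so that $|u|\ll\log y$. For $0<|h|<y$ put $u_h(n)=u(n+h)u(n)$.

We first bound the Fourier coefficients of the periodic function $u_h$. Write $u=\Lambda_y(\Lambda'-1)$, where
\[
\Lambda'(n)=\prod_{y\le p<y'}\frac p{p-1}\one_{p\nmid n}.
\]
The factor of $\Lambda'(n+h)\Lambda'(n)$ at $p$ has mean $1-(p-1)^{-2}$, and its other Fourier coefficients are at most $2p/(p-1)^2<1$. The factor of $\Lambda'$ at $p$ has mean $1$, and its other coefficients have modulus $1/(p-1)$. Hence all Fourier coefficients of $(\Lambda'(n+h)-1)(\Lambda'(n)-1)$ are $O(1/y)$. By the Chinese remainder theorem, those of $u_h$ are $O(y^{-1}\log^2y)$.

The function $u_h$ is a combination of four functions $\one_{y_1}(n+h)\one_{y_2}(n)$, with coefficients $O(\log^2y)$. Replace each of them by its majorant of level $D$ from Lemma~\ref{lm:sieve}, and call the result $u_h^*$. The mean of $|u_h-u_h^*|$ is negligible, both over $(N,2N]$ and over a full period. The frequencies of $u_h^*$ have denominators at most $D$, so they are $D^{-2}$-separated. Its coefficients have total size $O(D^2\cL)$. In $\E_{n\sim N}u_h^*(n)e(n\theta)$, all frequencies except the one nearest to $-\theta$ therefore contribute $O(D^4\cL/N)$. Thus
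\[
\sup_\theta|\E_{n\sim N}u_h(n)e(n\theta)|\ll y^{-1}\log^2y+\negl .
\]

By Bernstein's theorem, the Fourier coefficients of $\psi^{(h)}$ have total size $O(|h|)$. Apply \eqref{eq:vdc} with $H=\lfloor\min(y^{1/2},\cL^3)\rfloor$. Since $a(n+h)\ov{a(n)}=\psi^{(h)}(n\alpha)$, we get
\[
|\E_{n\sim N}u(n)a(n)|^2\ll\Big(\frac1H+\frac Hy\Big)\log^2y+\negl\ll y^{-2/5}+\cL^{-2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unif}]
Apply Lemma~\ref{lm:w} with $y=w,w^2,w^4,\dots$ until $Z$ is reached. This takes $O(\log\cL)$ steps. Together with Proposition~\ref{pr:main}, it gives both estimates for sums over $n\sim N$, whenever $2\le w\le Z$. Now decompose $(\sqrt N,N]$ dyadically and bound the remaining terms trivially.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $\phi(x)=cx+f(x)$. Let $\Gamma$ be the group of pairs $(k,\theta)\in\Z\times\Q/\Z$ for which $e(k\phi+\theta)$ is a measurable coboundary. Since $\alpha$ is irrational, $(0,\theta)\in\Gamma$ forces $\theta=0$. So $\Gamma$ embeds in $\Z$ and is cyclic. Let $d_T$ be the order of the second coordinate of a generator. If $T$ is ergodic, no $e(k\phi)$ with $k\ne0$ is a coboundary. Then $\Gamma$ is trivial and $d_T=1$.

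Both weights in the theorem have bounded mean, so it suffices to consider characters $g(x,y)=e(jx+ky)$. For these,
\[
g(T^n(x,y))=g(x,y)\,\psi^{(n)}(x),\qquad\psi=e(j\alpha+k\phi).
\]
Let $\sigma$ be the spectral measure of the global model for this $\psi$, and let $\theta\in\Q/\Z$ satisfy $d_T\theta\ne0$. By \eqref{eq:vdc} and the unique ergodicity of the rotation,
\[
\limsup_{N\to\infty}\ \sup_x\big|\E_{n\le N}e(n\theta)\psi^{(n)}(x)\big|^2\le\lim_{H\to\infty}\int\kappa_H(\theta+\theta')\,d\sigma(\theta')=\sigma(\{-\theta\}).
\]
An atom at $-\theta$ would give a nonzero $\rho\in L^2(\T)$ with $V\rho=e(-\theta)\rho$. Its modulus would be constant, so $e(\theta)\psi$ would be a coboundary. Since $e(j\alpha)$ is a coboundary, we would have $(k,\theta)\in\Gamma$, contrary to $d_T\theta\neq0$. So the limit is zero.

Now take $w>d_T$ and expand
\[
\Lambda_w(n)=\sum_{d\mid\prod_{p<w}p}\frac{\mu(d)}{\varphi(d)}\sum_{r\in(\Z/d\Z)^*}e(rn/d).
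\]
The terms with $d\mid d_T$ add up to $\frac{d_T}{\varphi(d_T)}\one_{(n,d_T)=1}$. We have just seen that the other terms contribute $o(1)$ to $\E_{n\le N}\Lambda_w(n)\psi^{(n)}(x)$, uniformly in $x$. Apply Theorem~\ref{thm:unif}, let $N\to\infty$, and then let $w\to\infty$. This proves the first assertion. The second follows because the Birkhoff averages of a uniquely ergodic map converge uniformly.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
(i) One implication is Theorem~\ref{thm:main}. Conversely, assume \eqref{eq:pnt}. The normalized averages along primes are contractions of $L^2(\lambda)$, and they converge to the integral on a dense subspace. They fix every invariant function, so $\lambda$ is ergodic. By \cite{Fu}, $T$ is then uniquely ergodic.

(ii) Since $\T^2$ is connected, $T^{d_T}$ is minimal. So for continuous $g\ge0$, $g\ne0$, the averages of $g(T^nz)$ over $n\equiv1\pmod{d_T}$ have a positive lower limit. Now apply Theorem~\ref{thm:main}.

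(iii) Here $(1,0)$ generates $\Gamma$, so $d_T=1$, and $T$ is not uniquely ergodic. Choose a real continuous $g$ and two ergodic measures giving it different integrals. By minimality and Baire's theorem, the Birkhoff averages of $g$ diverge on a residual set. By Theorem~\ref{thm:main}, so do the averages along primes.
\end{proof}

\section{Appendix}

\subsection{Notation and basic facts}

We write $\|\theta\|$ for the distance to the nearest integer, $\tau$ and $\tau_3$ for the divisor functions, and $\widehat\sigma(r)=\int e(r\theta)\,d\sigma(\theta)$. The cocycle $\psi^{(n)}$ is extended to $n\le0$ by the identity $\psi^{(n+r)}(x)=\psi^{(n)}(x)\psi^{(r)}(x+n\alpha)$. A \emph{measurable coboundary} is a function $\rho(x)/\rho(x+\alpha)$ with $\rho\colon\T\to\mathbb S^1$ measurable.

\paragraph{H\"older functions.}
Let $0<\gamma<1$. The Fej\'er mean of $\Psi$ of degree $X$ is uniformly within $O([\Psi]_\gamma X^{-\gamma})$ of $\Psi$. It has the same integral as $\Psi$, and its coefficients are bounded by those of $\Psi$. For $\gamma>1/2$, Bernstein's theorem gives $\sum_j|\widehat\Psi(j)|\ll\|\Psi\|_\infty+[\Psi]_\gamma$. See \cite{Kz}.

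\paragraph{Van der Corput's inequality.}
If $m$ runs over $M\ge H$ consecutive integers, and $|v|\le U$ on the $H$-neighbourhood of this range, then
\begin{equation}\label{eq:vdc}
|\E_mv(m)|^2\le\operatorname{Re}\sum_hW_H(h)\,\E_mv(m+h)\ov{v(m)}+O(U^2H/M).
\end{equation}

\paragraph{Bessel's inequality and the large sieve.}
For finitely many vectors $y_i$ and a vector $y$ in a Hilbert space,
\begin{equation}\label{eq:bessel}
\sum_i|\langle y,y_i\rangle|^2\le\|y\|^2\max_i\sum_{i'}|\langle y_i,y_{i'}\rangle| .
\end{equation}
If the points $\theta_j\in\T$ are $\delta$-separated and $m$ runs over $M$ consecutive integers, then the matrix $(e(m\theta_j))$ has squared norm at most $M+\delta^{-1}$. See \cite[Chapter 7]{IK}.

\subsection{Exponential sums and sieve weights}

If $(l,q)=1$, $|\alpha-l/q|\le q^{-2}$ and $X\ge1$, then \cite[Chapter 13]{IK}
\begin{equation}\label{eq:vin}
\sum_{d\le X}\min\Big(\frac{X'}d,\frac1{\|d\alpha\|}\Big)\ll\Big(\frac{X'}q+X+q\Big)\log(2qX).
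\end{equation}

We also use the following bound for incomplete Kloosterman sums:
\begin{equation}\label{eq:kl}
\sum_{\substack{K<k\le2K\\ (k,q)=1}}e\Big(\frac{jk+j'\bar k}q\Big)\ll\tau(q)^2\Big(K\frac{(j',q)^{1/2}}{q^{1/2}}+q^{1/2}\log 2q\Big).
\end{equation}
To see it, recall Weil's bound \cite[Chapter 11]{IK}: the $\xi$th Fourier coefficient of $\one_{(k,q)=1}e(j'\bar k/q)$ is at most $\tau(q)q^{-1/2}(\xi,j',q)^{1/2}$. For each $d\mid(j',q)$, the sums $\sum_ke((\xi+j)k/q)$ over the frequencies $\xi\equiv0\pmod d$ have total size $O(K+(q/d)\log2q)$. Multiplying by $\tau(q)q^{-1/2}d^{1/2}$ and summing over $d$ gives \eqref{eq:kl}.

\begin{lm}[Fundamental lemma, {\cite[Lemma 6.8]{FI}}]\label{lm:sieve}
Let $z\ge2$ and $t\ge20$. Fo each prime $p<z$, let $\Omega_p$ be a set of at most $\min(2,p-1)$ residue classes modulo $p$. Let $\chi$ be the indicator of the integers lying in no $\Omega_p$. Then $\chi^-\le\chi\le\chi^+$ for some functions
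\[
\chi^\pm(n)=\sum_{d\le z^t,\ d\mid\prod_{p<z}p}\lambda_d^\pm\,\one_{n\in\Omega_p\text{ for all }p\mid d},\qquad|\lambda_d^\pm|\le1,
\]
whose mean values are $(1+O(e^{-t}))\prod_{p<z}(1-|\Omega_p|/p)$.
\end{lm}

We call $z^t$ the \emph{level}. For $z\le Z$ and level $D$ we have $t\ge\cL^{1/10}$, and $\chi^\pm$ is a combination of at most $D^2$ indicators of residue classes. So the mean of $\chi^+-\chi$ is negligible, both over $(N,2N]$ and over a full period. If $\Omega_2$ contains both classes, then $\chi=0$ and there is nothing to approximate.

\subsection{A remark on the exponent $1/2$}

Apart from Bernstein's theorem, the assumption $\gamma>1/2$ is needed in three places. The function $\psi^{(r)}$ has about $r^{1/\gamma}$ significant frequencies. This allows type II sums only for $K<N^{\gamma/(1+\gamma)}$, whereas the sieve needs $K=N^{1/3}$. The same restriction limits $R$, which must exceed $N^{1/3}$ for Theorem~\ref{thm:mrstt} to apply. Finally, our two arguments for $b_0$ in case (II) cover $K<q^\gamma$ and $K>q^{1/2}$, and these ranges must overlap.

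Theorem~\ref{thm:unif} cannot be extended to all $\gamma>0$ without new information on primes in short intervals. Take $\alpha=1/N$ and $H=N^{\gamma/(1+\gamma)}$, and cut $[0,N]$ into intervals of length about $H$. Let $F$ be a smooth $N$-periodic function that takes a prescribed value in $[0,1]$ on all but a proportion $\delta$ of each interval, with $F'\ll(\delta H)^{-1}$ and $F''\ll(\delta H)^{-2}$. Put
\[
\psi(t)=e(F(Nt+1)-F(Nt)).
\]
Then $[\psi]_\gamma\ll_\delta1$ and $\psi^{(n)}(0)=e(F(n)-F(0))$. Choose the prescribed values so that the sums of $\Lambda-\Lambda_w$ over the intervals have aligned phases, and bound the transition zones by the Brun--Titchmarsh inequality. Theorem~\ref{thm:unif} for the exponent $\gamma$ would then give the prime number theorem in almost all intervals of length $H$. For $\gamma<2/13$, this is beyond the range $H\ge N^{2/15+\vep}$ of Guth and Maynard \cite{GM}.

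\end{document}
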